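\documentclass[12pt,reqno]{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb,amsmath,fullpage,hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathbb K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fd}{\mathfrak d}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\ff}{\mathbf f}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Eff}{Eff}
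\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\err}{err}

\begin{document}

\title{Campana points on almost homogeneous varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove log Manin's conjecture, for the log anticanonical height, for klt Campana points on every smooth projective equivariant compactification of a homogeneous space of a connected linear algebraic group with connected stabilizer. For rational points we obtain Peyre's constant. For compactifications of groups we obtain the constant conjectured by Chow, Loughran, Takloo-Bighash and Tanimoto. The proof uses the recently established height inequality of Vojta.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Manin's conjecture \cite{FMT,Pey} predicts the number of rational points of bounded height on a variety whose anticanonical class is sufficiently positive. Many of the known cases come from group actions. They include flag varieties \cite{FMT}, toric varieties \cite{BT}, compactifications of vector groups \cite{CLT}, two-sided compactifications of adjoint and of unipotent groups \cite{STT,GMO,ST}, and certain quotients of semi-simple groups \cite{GO}. Very recently Takloo-Bighash, Tanimoto and Tschinkel \cite{TTT} treated one-sided compactifications of semi-simple groups, those of solvable groups (under a normal crossings hypothesis in the mixed case), and a class of spherical spaces.

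The analogous conjecture for Campana points was formulated in \cite{PSTVA}. Among group compactifications it is known for vector groups \cite{PSTVA}, two-sided compactifications of the Heisenberg group \cite{Xiao}, toric varieties \cite{SS}, and wonderful compactifications of adjoint groups of rank at least two \cite{CLTT}. The last paper also proposes a formula for the leading constant. Campana points have adelic density zero, so they are not covered by equidistribution of rational points, and they are left open in \cite{TTT}. Here we treat all connected linear groups and all connected stabilizers at once.

\subsection{The main result}

Let $G$ be a connected linear algebraic group over a number field $F$. Let $X$ be a smooth projective geometrically integral $G$-variety of positive dimension with a dense open orbit $U$. Assume that the stabilizer $H$ of a geometric point of $U$ is connected. Let $(D_\alpha)_{\alpha\in\mathcal A}$ be the prime divisors contained in $X\setminus U$. Choose integers $m_\alpha\geq1$ and put
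\[
\epsilon_\alpha=1-1/m_\alpha,\qquad D_\epsilon=\sum_\alpha\epsilon_\alpha D_\alpha,\qquad L=-(K_X+D_\epsilon).
\]
We assume that the support of $D_\epsilon$ has strict normal crossings. Nothing is assumed about the rest of the boundary. An integral model away from a finite set of places $S$ determines the set $U(F)_\epsilon$ of Campana points in $U$ (Section~\ref{ss:campana}). Let $\mathsf H$ be the height given by a continuous adelic metric on $L$.

\begin{theo}\label{theo:main}
Suppose that $U(F)_\epsilon\neq\emptyset$, and let $b$ be the rank of $\Pic X$. Then
\[
\#\{x\in U(F)_\epsilon:\mathsf H(x)\leq B\}=\mathsf c\,B(\log B)^{b-1}(1+o(1)),\qquad B\to\infty,
\]
where $\mathsf c>0$ is given by \eqref{eq:constant}.
\end{theo}

These are the exponents predicted in \cite{PSTVA}, and only the boundary has to be removed. Neither $G$ nor $H$ need be reductive or split.

The proof relies on Vojta's height inequality, established in the December 2026 preprint \cite{Ope}, as does the semi-simple case of \cite{TTT}. We use exactly the statement in Theorem~\ref{thm:vojta}, and only in Lemma~\ref{lem:slope}. We do not obtain a power saving, and unlike \cite{CLTT} we consider only the log anticanonical height.

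\subsection{The leading constant}

Let $\Br_1(X,D_\epsilon)$ be the group of classes in $\Br_1U$ whose residue along each $D_\alpha$ is killed by $m_\alpha$. For such a class $\beta$, set
\[
\widehat\tau(\beta)=\mathsf L^*(\Pic\bar X,1)\prod_v\mathsf L_v(\Pic\bar X,1)^{-1}\int_{U(F_v)}e^{2\pi i\operatorname{inv}_v\beta(x)}\,\delta_{\epsilon,v}(x)\,\mathsf H_v(D_\epsilon,x)\,\mathrm d\tau_{X,v},
\]
as in \cite[Section 8]{CLTT}. Here $\delta_{\epsilon,v}$ is the indicator function of the local Campana points, and $\mathsf H_v(D_\epsilon,\cdot)\tau_{X,v}$ is the local measure determined by the metric on $L$.

\begin{theo}\label{theo:constant}
Suppose in addition that every $m_\alpha$ is prime to the order of $\Pic\bar H$. Then
\[
\mathsf c=\frac{1}{(b-1)!}\prod_{\alpha}\frac1{m_\alpha}\int_{\Eff(X)^\vee}e^{-\langle L,a\rangle}\,\mathrm da\sum_{\beta\in\Br_1(X,D_\epsilon)/\Br F}\widehat\tau(\beta).
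\]
\end{theo}

This is the constant of \cite[Conjecture 8.3]{CLTT}. The hypothesis is automatic in two main cases.
\begin{itemize}
\item If all $m_\alpha=1$, the formula is Peyre's. Thus Manin's conjecture with Peyre's constant holds for every almost homogeneous variety as above that has a rational point in $U$.
\item If $H=1$, it gives the conjectured constant for all multiplicities on all one-sided compactifications of connected linear groups. This includes the rank one wonderful compactifications excluded in \cite{CLTT}.
\end{itemize}
Without the hypothesis, formula \eqref{eq:constant} can involve transcendental Brauer classes.

\subsection{Methodology}

We lift Campana points to coverings of universal torsors and prove a Hardy--Littlewood formula there (Theorem~\ref{thm:cone}). Twisting the count by $g\in G'(\A)$, where $G'$ is the kernel of the characters of $G$, gives a function on $G'(\A)/G'(F)$. Its mean is computed by Tamagawa numbers. We must show that it is asymptotically constant.

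This is done in two steps. First, Vojta's inequality bounds the size of a set of rational points by the arithmetic degree of the tangent spaces of its Zariski closure. This gives upper bounds in the cusp and in residue classes that are sharp up to a factor $B^\varepsilon$. Second, each prime at which a point meets the boundary gives a Hecke operator. An entropy argument with two groups of such primes turns an upper bound with exponent loss $\kappa$ into one with loss $\kappa^{6/5}$ at a smaller scale. Iteration gives equidistribution.

From the strategy described in \cite{TTT} we take the count in translated height boxes, the use of transverse contacts as averaging operators, and the application of Vojta's inequality to tangent lattices to control the cusp. The use of fibre powers goes back to \cite{CHM}; see \cite{BD} and the work cited there for its use with Vojta's inequality in counting. The nonstandard language follows \cite{Hru}. The insertion of primes is in the spirit of \cite{BSZ}, and the entropy lemma is a form of the conditioning argument of \cite{RT}; compare also \cite{Tao}.

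\subsection{Structure of the paper}

Section~\ref{sec:notation} fixes notation. Section~\ref{sec:cones} states the Hardy--Littlewood formula, and Section~\ref{sec:mean} computes its main term. Sections~\ref{sec:vojta} and~\ref{sec:upper} prove the upper bounds. Section~\ref{sec:hecke} constructs the Hecke operators, and Section~\ref{sec:equi} proves equidistribution. Theorems~\ref{theo:main} and~\ref{theo:constant} are deduced in Sections~\ref{sec:descent} and~\ref{sec:constant}.

\section{Notation, conventions, and preliminaries}\label{sec:notation}

\subsection{Varieties and groups}

We write $\A=F_\infty\times\A_f$ for the adeles, $q_v$ for the size of the residue field at $v$, and $\bar Y$ for $Y_{\bar F}$. For $\beta\in\Br Y$ and $y\in Y(\A)$, put $e_\beta(y)=\exp(2\pi i\sum_v\operatorname{inv}_v\beta(y_v))$. The letters $c$ and $C$ denote small and large positive constants, which depend only on the fixed data and may change from line to line.

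For a connected linear group $G$, let $\widehat G$ be its geometric character group and $G'$ the common kernel of these characters. Call $G$ \emph{good} if the semi-simple quotient of $G'$ is simply connected. Then $\Pic\bar G=0$, $\Br\bar G'=0$, and $[G']=G'(\A)/G'(F)$ has Tamagawa volume one.

Every $G$ is the quotient of a good group by a central torus \cite{CT}. Passing to this group keeps stabilizers connected and replaces $\Pic\bar H$ by a quotient. So we assume from now on that $G$ is good.

\subsection{Campana points}\label{ss:campana}

Fix a regular projective model of $X$ over $\mathcal O_{F,S}$. For $v\notin S$, let $\delta_{\epsilon,v}(x)=1$ if, for every $\alpha$, the intersection multiplicity of $x\in X(F_v)$ with the closure of $D_\alpha$ is either $0$ or at least $m_\alpha$. Otherwise let $\delta_{\epsilon,v}(x)=0$. This function is locally constant. For $v\in S$ put $\delta_{\epsilon,v}=1$. Then $\delta_\epsilon=\prod_v\delta_{\epsilon,v}$ cuts out $U(F)_\epsilon$.

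\subsection{Vojta's inequality}

We need the following special case of \cite[Theorem A]{Ope}.

\begin{thm}\label{thm:vojta}
Let $W$ be a smooth projective variety over $\Q$, let $D$ be a strict normal crossings divisor, let $A$ be ample, and let $\varepsilon>0$. All $x\in W(\Q)$ outside a proper closed subset satisfy
\[
h_{K_W+D}(x)\leq N^{(1)}(D,x)+\varepsilon h_A(x)+O(1).
\]
Here $N^{(1)}(D,x)$ is the sum of $\log p$ over the primes at which $x$ meets $D$ in a fixed model.
\end{thm}

\section{Almost homogeneous cones}\label{sec:cones}

\begin{defn}
A \emph{cone} consists of a good group $G$, a split central torus $Z_0\subset G$, and a smooth geometrically integral quasi-affine $G$-variety $Y$ such that:
\begin{enumerate}
\item $Y$ has a dense orbit $V$ with connected geometric stabilizer $H$;
\item $\bar F[Y]^\times=\bar F^\times$, $\Pic\bar Y=0$, and $F[Y]^{Z_0}=F$.
\end{enumerate}
A real cocharacter $\xi$ of $Z_0$ is \emph{positive} if it pairs positively with every nonzero weight of $F[Y]$.
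\end{defn}

A cone has a nowhere vanishing top form $\omega$, unique up to a scalar, on which $G$ acts by a character $\chi_\omega$. Let $\tau_Y$ be its Tamagawa measure, which converges by \eqref{eq:local} below. Put $\mathsf V(t)=|\chi_\omega(t)|$. Given $\xi$, let $t_B\in Z_0(F_\infty)$ be the positive diagonal element with $|\chi(t_B)|=B^{\langle\chi,\xi\rangle}$ for all characters $\chi$.

\begin{thm}\label{thm:cone}
Let $Y$ be a cone and let $\xi$ be positive. For every $\phi\in C_c(V(F_\infty)\times Y(\A_f))$,
\[
\lim_{B\to\infty}\frac1{\mathsf V(t_B)}\sum_{x\in V(F)}\phi(t_B^{-1}x)=\sum_{\beta\in\Br Y/\Br F}\int_{Y(\A)}\phi\,e_\beta\,\mathrm d\tau_Y .
\]
\end{thm}

For each prime divisor $D_\alpha\subset Y\setminus V$, choose a geometric component. Let $F_\alpha$ be its field of definition and $z_\alpha\in F_\alpha[Y]$ an equation for it. Put $R=\prod_\alpha R_{F_\alpha/F}\mathbb G_m$. The $z_\alpha$ define a map $\pi:V\to R$, with fibres $V_n$.

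\begin{lem}\label{lem:structure}
We have $\bar F[V]^\times/\bar F^\times=\widehat R$ and $\Pic\bar V=0$. The map $\pi$ is equivariant for a surjection $G\to R$ with connected kernel. Each $V_n$ is homogeneous under $G'$, with geometric stabilizer conjugate to $H'$.
\end{lem}

\begin{proof}
The first assertion follows from the divisor sequence for $V\subset Y$. By Rosenlicht's lemma, $\widehat R$ is the group of characters of $G$ trivial on $H$. Hence the kernel of $G\to R$ is $G'H$. Finally $\Pic\bar V$ is the cokernel of $\widehat G\to\widehat H$. So every character of $H$ extends to $G$, and $H\cap G'=H'$.
\end{proof}

By \cite[Proposition 6.10]{San}, the kernel of the pullback $\Br\bar V\to\Br\bar G$ along an orbit map is the finite group $\Pic\bar H$. This kernel is independent of the base point. Let $\mathfrak B$ be its subgroup of Galois invariants.

\begin{lem}\label{lem:brauer}
Every element of $\mathfrak B$ lifts to $\Br V$, and restriction identifies $\mathfrak B$ with $\Br V_n/\Br F$ for all $n\in R(F)$. Moreover $\Br\bar Y\subset\Pic\bar H$, and $\Br Y/\Br F=\mathfrak B\cap\Br\bar Y$.
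\end{lem}

\begin{proof}
We use the Hochschild--Serre spectral sequence. The groups $H^3(F,\mathbb G_m)$ and $H^3(F_\alpha,\Z)$ vanish, so $H^3(F,\bar F[V]^\times)=0$. This gives the lifting.

The varieties $\bar Y$ and $\bar V_n$ have trivial Picard group and only constant units. Their Brauer groups modulo constants are therefore the invariants of the geometric Brauer groups. Also $\Br\bar V_n=\Pic\bar H'=\Pic\bar H$.

Finally $H^1(\bar Y,\mu_j)=0$ for all $j$. By the K\"unneth formula for the action map, a class in $H^2(\bar Y,\mu_j)$ pulls back to a primitive class in $H^2(\bar G,\mu_j)$. That group is the exterior square of $H^1$, and has no nonzero primitive element. Hence $\Br\bar Y\subset\Pic\bar H$.
\end{proof}

We fix lifts of the elements of $\mathfrak B$, taken in $\Br Y$ whenever possible.

\section{Height integrals I: mean values}\label{sec:mean}

\subsection{The mean value formula}

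For a function $\varphi$ on $V(\A)$, put
\[
\mathsf P(\varphi)=\sum_{n\in R(F)}\int_{V_n(\A)}\varphi .
\]
The fibres carry the Tamagawa measures of $\omega/\mathrm dn$, where $\mathrm dn$ is an additive volume form on $\prod_\alpha F_\alpha$.

\begin{lem}\label{lem:mean}
For $\varphi\geq0$ we have
\[
\int_{[G']}\sum_{x\in V(F)}\varphi(gx)\,\mathrm dg=\mathsf P\Big(\varphi\sum_{\beta\in\mathfrak B}e_\beta\Big)\leq\#\mathfrak B\cdot\mathsf P(\varphi).
\]
\end{lem}

\begin{proof}
We apply the computation of \cite{BR} to each fibre with an adelic point. Such a fibre has a rational point by \cite{Bor}, since $\Br_1V_n$ is constant. For $x\in V_n(F)$, let $H'_x$ be its stabilizer in $G'$. The rational orbit of $x$ contributes $\tau(H'_x)\int_{G'(\A)x}\varphi$.

We have $\Pic H'_x=\Br V_n/\Br F=\mathfrak B$. The Tamagawa number formula \cite[Theorem 10.1]{San} gives $\tau(H'_x)=\#\mathfrak B/\#\mathrm{Sha}^1(H'_x)$. By Kottwitz's exact sequence and the Hasse principle for $G'$, an adelic orbit contains a rational point $x$ exactly when it is orthogonal to $\mathfrak B$ (see \cite[Section 3]{CTX}). It then contains $\#\mathrm{Sha}^1(H'_x)$ rational orbits. Unipotent radicals affect none of these statements. So the density is $\#\mathfrak B$ on the orthogonal complement of $\mathfrak B$, and zero elsewhere.
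\end{proof}

For a product function we have $\mathsf P(\varphi)=\sum_n\prod_v\rho_v(n)$, where $\rho_v$ is the local fibre integral. Take $\varphi_v=1_{Y(\mathcal O_v)}$ with $v$ outside a finite set. Since $G(\mathcal O_v)\to R(\mathcal O_v)$ is onto, $\rho_v(n)$ depends only on the ideal $\fn=(n)$. Lemma~\ref{lem:structure} and the Lang--Weil estimate give
\begin{equation}\label{eq:local}
\rho_v(1)=1+O(q_v^{-2}),\quad \rho_v(\mathfrak p)=1+O(q_v^{-1/2}),\quad \vol\{y:\mathrm N\fn\geq q_v^2\}=O(q_v^{-2}),
\end{equation}
where $\mathfrak p$ is any prime of degree one over $v$. We also use the following consequence of resolution of singularities. For a nonzero regular function $f$ and small $\sigma>0$, the function $|f|_v^{-\sigma}$ is locally integrable, and $\int_{Y(\mathcal O_v)}|f|_v^{-\sigma}=O(1)$ uniformly in $v$.

\subsection{Set-up over $\Q$}

Weil restriction preserves cones and Tamagawa measures. It preserves $\Br Y/\Br F$ and its pairing, by the K\"unneth formula and Shapiro's lemma. So we take $F=\Q$ until the end of Section~\ref{sec:equi}. It suffices to treat $\phi=\prod_v\phi_v\geq0$ with $\phi_\infty$ smooth and each $\phi_p$ locally constant.

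Write $G=N\rtimes M$, with $N$ unipotent and $M$ reductive. Let $Z\supset Z_0$ be the connected centre of $M$. Let $Z_B(s)$ be the ball of radius $s$ about $t_B$ in $Z(\R)^0$, for an invariant metric. Put $\phi_t(y)=\mathsf V(t)^{-1}\phi(t^{-1}y)$.

Fix a neat compact open subgroup $K=\prod K_p\subset G(\A_f)$ preserving $\phi$, and put $K'=K\cap G'(\A_f)$. Define
\[
\mathbf G=K\,G'(\A)\,G(\Q),\qquad \cQ=\mathbf G/G(\Q),\qquad \cM=\mathbf G\times^{G(\Q)}V(\Q).
\]
Then $K\backslash\cQ=K'\backslash[G']$. The group $\mathbf G$ preserves a probability measure on $\cQ$. It also preserves the measure $\mathsf m$ on $\cM$ obtained by counting along the fibres of $\cM\to\cQ$. A point $(g,x)\in\cM$ has images $z\in\cQ$ and $y=gx\in V(\A)$. Our main object is the measure
\[
\nu_t=\phi_t(y)\,\mathsf m .
\]

Choose a fundamental domain $\mathfrak F\subset G'(\A)$ for $K\backslash\cQ$ inside a Siegel set. Its elements have finite part in a finite set, and archimedean part $g_0au$. Here $g_0$ and $u$ lie in compact subsets of $M'(\R)$ and $N(\R)$, and $a$ lies in the contracting chamber of a maximal split torus $A\subset M'$. Let $\hgt(g)\geq1$ be the norm of $\Ad g_\infty$ on $\fg/\fn$. We use $\mathfrak F$ to view $\hgt$ as a function on $\cQ$. By reduction theory, it changes by bounded factors under bounded translations, and $\vol\{\hgt>h\}\ll h^{-c}$. Points of $K\backslash\cM$ will be written $(g,x)$ with $g\in\mathfrak F$.

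Call a prime \emph{good} if it lies outside a sufficiently large fixed finite set. At a good prime all the data have good reduction, $K_p=G(\Z_p)$, $\phi_p=1_{Y(\Z_p)}$, and $g_p=1$ on $\mathfrak F$. The letter $Q$ always denotes a product of good primes, and $K(Q)$ is the congruence subgroup of level $Q$.

\subsection{Volumes}

\begin{lem}\label{lem:volume}
There is $\theta>0$ such that the following hold for $t\in Z_B(\theta\log B)$.
\begin{enumerate}
\item Let $w$ be a $K(Q)$-invariant function on $\prod_{p\mid Q}Y(\Z_p)$ with $|w|\leq1$. Then
\[
\mathsf P(w\phi_t)=\int w\phi\,\mathrm d\tau_Y+O(Q^CB^{-\theta}).
\]
\item Let $f$ be a tuple of regular functions with $G$-stable span and with zero locus of codimension at least two. Then $\mathsf P(\phi_t\prod_p\|f\|_p^{-\sigma})\ll_f1$ for some $\sigma>0$.
\end{enumerate}
\end{lem}

\begin{proof}
For good $p\nmid Q$, write $\rho_p=\sum_\fd h_p(\fd)1_\fd$ by M\"obius inversion. By \eqref{eq:local} and H\"older's inequality, for small $c$,
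\[
|h_p(1)-1|+\sum_{\fd\neq1}|h_p(\fd)|\,\mathrm N\fd^{-1+c}\ll p^{-1-c}.
\]
At the other primes, $\rho_p$ is invariant under a congruence subgroup of the units. We expand it in cosets of this subgroup, at a total cost $O(Q^C)$.

The archimedean factor is a smooth function with compact support in $R(\R)$, dilated by at least $B^c$ in each coordinate. Summing it over an ideal of norm $\mathrm N\fd$, subject to the congruence conditions, gives the expected integral with relative error $O(Q^C\mathrm N\fd\,B^{-c})$. The sum is also always $\ll$ the integral divided by $\mathrm N\fd$, since nonzero elements of an ideal have at least its norm. Use the first estimate for $\mathrm N\fd\leq B^{c/2}$ and the second otherwise. This proves (1).

In (2), H\"older's inequality shows that the weight changes $\phi_p$ by $O(p^{-3/2})$ in $L^1$. So $\sum|h(\fd)|/\mathrm N\fd$ still converges, and the second estimate applies.
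\end{proof}

\begin{prop}\label{prop:mass}
The total mass of $\nu_{t_B}$ tends to the right-hand side in Theorem~\ref{thm:cone}.
\end{prop}

\begin{proof}
We evaluate each term in Lemma~\ref{lem:mean}. If $\beta\in\Br Y$, apply Lemma~\ref{lem:volume}(1) to the test function $e_\beta\phi$.

Otherwise $\beta$ has a nonzero residue along a geometric boundary divisor. Geometrically $\beta$ comes from the equivariant torsor $G\to V$, so it is $G$-invariant over some number field. For almost all $p$ split in a large enough field, its evaluation is thus $K_p$-invariant. On points meeting the divisor transversally, the evaluation is the value of the residue at Frobenius. This has average $O(p^{-1/2})$ by Lang--Weil.

Let $w_p=1/2$ on the fibres with $\fn=\mathfrak p$, where $\mathfrak p$ corresponds to this divisor, and let $w_p=1$ elsewhere. For any finite set of large split primes we obtain $|\mathsf P(e_\beta\phi_t)|\leq\mathsf P(\phi_t\prod w_p)$. The limit of the right side is $\ll\prod(1-1/(3p))$, which can be made arbitrarily small.
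\end{proof}

This proves Theorem~\ref{thm:cone} if $V(\Q)$ is empty. From now on we fix $x_0\in V(\Q)$, with stabilizer $H$.

\section{Heights of tangent spaces}\label{sec:vojta}

\subsection{Nonstandard notation}

Let ${}^*\Q$ be an ultrapower of $\Q$ and let $\Lambda$ be an infinite hyperreal. For $a>0$, write $\lg a$ for the standard part of $\log a/\log\Lambda$. With $H$ the usual height, define the subfields
\[
\K=\{x\in{}^*\Q:\lg H(x)<\infty\},\qquad \Bbbk=\{x\in{}^*\Q:\lg H(x)=0\}.
\]
Varieties over these fields are varieties in the ordinary sense, so they have standard degree.

We often use the following consequence of countable saturation. Given an internal set $\cS$ and a countable field $k_0$, let $W$ be a minimal $k_0$-variety with $\lg\#(\cS\cap W)=\lg\#\cS$. Then $\cS$ has an internal subset with the same $\lg\#$, all of whose points are generic in $W$ over $k_0$.

Consider a finite-dimensional ${}^*\Q$-space with an internal adelic family of norms. Its \emph{degree} is $-\lg$ of the covolume of the corresponding lattice. Degree is additive in exact sequences, and decreases when the norms increase.

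Let $W$ be locally closed in an affine space. Let $\ff$ be a finite tuple of rational functions on $W$ that includes the coordinates. At a smooth point $x$ where $\ff$ is defined, put
\[
\|w\|_{\ff,v}=\max_i\frac{|\mathrm df_i(w)|_v}{\max(1,|f_i(x)|_v)^2},\qquad w\in T_xW.
\]
These are the norms induced from $(\mathbb P^1)^e$, where $e$ is the length of $\ff$. We write $\deg_\ff$ for the associated degree.

\subsection{Positivity}

\begin{lem}\label{lem:slope}
Let $\mathbf s$ be a finite tuple in $\K$. Let $W$ and $\ff$ be defined over $\Q(\mathbf s)$, and let $x\in W(\K)$ be generic over $\Q(\mathbf s)$. Then every quotient of $T_xW$ has $\deg_\ff\geq-2\sum_i\lg H(s_i)$.
\end{lem}

\begin{proof}
First let $\mathbf s$ be empty, and suppose that some quotient has negative degree. Its kernel has finite degree, so it is defined over $\K$. Together with $x$ it generates a finitely generated subfield of $\K$. Let $W_1$ be a smooth projective model of this field, with generic point $x_1\in W_1(\K)$.

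We may assume that $\ff$ is a morphism on $W_1$, and that $T_xW$ and the kernel extend to subbundles of $\ff^*T_{(\mathbb P^1)^e}$. Their quotient $\mathcal V$ receives a generically surjective map from $T_{W_1}$. The functional $\gamma(\mathcal L)=\lg H_{\mathcal L}(x_1)$ is nonnegative on effective divisors. It therefore defines a Galois-invariant movable real curve class, and $\gamma(\det\mathcal V)<0$.

So $T_{W_1}$ has a negative Harder--Narasimhan slope with respect to $\gamma$. Let $\mathcal F$ be the part with positive slopes, possibly zero. Then $\mathcal N=\det(T_{W_1}/\mathcal F)^\vee$ satisfies $\gamma(\mathcal N)>0$. The tensor product theorem \cite{GKP} shows that $\mathcal F$ is a foliation. A foliation with positive minimal slope for a movable class has algebraic leaves \cite[Theorem 1.1]{CP}. Hence $\mathcal F$ comes from a dominant rational map, defined over $\Q$.

By \cite{ADK}, this map has a toroidal model $\varphi:W_2\to W_3$ between smooth projective varieties, with $W_2$ dominating $W_1$. Let $D$ be the boundary of $W_3$ and let $D'=\varphi^{-1}(D)_{\rm red}$. Since $\varphi$ is log smooth, the saturation of $\varphi^*K_{W_3}$ in $\Omega_{W_2}^{\dim W_3}$ is $\varphi^*(K_{W_3}+D)-D'$. It contains the pullback of $\mathcal N$. Thus
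\[
\gamma(\varphi^*(K_{W_3}+D))>\gamma(D').
\]
But $N^{(1)}(D,\varphi(x_1))\leq h_{D'}(x_1)+O(1)$, and $\varphi(x_1)$ is generic in $W_3$. This contradicts Theorem~\ref{thm:vojta}.

In general, apply this to the locus of $(x,\mathbf s)$ over $\Q$ and the tuple $(\ff,\mathbf s)$. Its tangent space contains $T_xW$. The quotient injects into the tangent space of a product of lines at $\mathbf s$, so it has degree at most $2\sum\lg H(s_i)$. Additivity finishes the proof.
\end{proof}

\subsection{Counting}

Say that a nonempty internal set $\cS\subset W(\K)$ \emph{fills} $W$ if each proper closed subset of $W_\K$ contains an infinitesimal proportion of $\cS$. Every nonempty internal set of $\K$-points has a subset of non-infinitesimal proportion that fills a geometrically irreducible variety. We always discard singular points.

\begin{lem}\label{lem:count}
If $\cS$ fills $W$ and $\ff$ is defined over $\K$, then $\lg\#\cS\leq\sup_{x\in\cS}\deg_\ff T_xW$.
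\end{lem}

\begin{proof}
Let $\Delta$ be an upper bound for the degrees, and fix $\theta>0$. Let $W$ and $\ff$ be defined over $\Q(\mathbf s)$.

The points whose tangent space has a quotient of covolume greater than $\Lambda^\theta$ are not Zariski dense. Otherwise, for any $j$, saturation gives $j$ of them forming a generic point of $W^j$ over $\Q(\mathbf s)$. Its tangent space has a quotient of degree at most $-j\theta$, contradicting Lemma~\ref{lem:slope} for large $j$. Discard these points.

Suppose $\dim W>0$. On a positive proportion of $\cS$, one function $f$ among the $f_i^{\pm1}$ satisfies $|f(x)|_\infty\leq1$ and $\|\mathrm df\|_\infty\gg1$. Put $r=\lceil\Lambda^\theta\rceil$. Choose an integer $n$ such that $|rf-n|_\infty\leq1$ on a subset of proportion $\gg1/r$. Adjoin $rf-n$ to $\ff$. On that subset, this lowers the degree of $T_xW$ by at least $\theta$. Now pass to a further subset that fills a subvariety $W'$.

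If $W'=W$, we may replace $\Delta$ by $\Delta-\theta$, and $\lg\#\cS-\Delta$ has not decreased. If $W'\neq W$, the second paragraph allows us to replace $\Delta$ by $\Delta+\theta$. Then $\lg\#\cS-\Delta$ has decreased by at most $2\theta$.

Repeat this step. The second case occurs at most $\dim W$ times. The first cannot occur forever, since $\Delta\geq-\theta$ throughout. We end with a single point, for which $\lg\#\cS-\Delta\leq0$. So initially $\lg\#\cS-\Delta\leq2\theta\dim W$, and $\theta$ was arbitrary.
\end{proof}

Now let $k_0\subset\Bbbk$ be finitely generated and let $W$ be a $k_0$-variety. Let $\ff_{\mathbf a}$ be a tuple of Laurent polynomials in variables $\mathbf a=(a_i)$, with coefficients in $k_0(W)$, that includes the coordinates. Fix positive hyperreals $a_i^0$ with $\lg a_i^0$ finite. Call norms on $T_xW$ \emph{admissible} if the following holds: for all positive $a_i\in\K$ with $\lg(a_i/a_i^0)=0$, they are bounded by $c_v\|\cdot\|_{\ff_{\mathbf a},v}$ for some $c_v$ with $\lg\prod_vc_v=0$.

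\begin{prop}\label{prop:count}
Let $\cS\subset W(\K)$ be an internal set of points generic over $k_0$. For admissible norms, $\lg\#\cS\leq\sup_{x\in\cS}\deg T_xW$.
\end{prop}

\begin{proof}
Fix $x\in\cS$ and an integer $j\geq1$. Choose positive $s_i\in\K$, algebraically independent over $k_0(x)$, with $\lg(s_i^j/a_i^0)=0$ and $\lg H(s_i)=O(1/j)$. This is possible because $\Bbbk$ has uncountable transcendence degree. Apply Lemma~\ref{lem:slope} with $a_i=s_i^j$, and let $j\to\infty$. We find that every quotient of $T_xW$ has nonnegative degree for the given norms.

Pass to a subset filling some $W'\subset W$. Lemma~\ref{lem:count} gives $\lg\#\cS\leq\sup\deg T_xW'$, and $\deg T_xW'\leq\deg T_xW$ by the first paragraph.
\end{proof}

\section{The cusp and residue classes}\label{sec:upper}

Embed $Y$ in a representation of $G$, with coordinates that are eigenvectors for $Z_0A$. For a smooth point $x$ of a subvariety $W\subset V$, put
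\[
\fl_x=\{w\in\fg:wx\in T_xW\},\qquad\text{so that}\qquad\fg/\fl_x\cong T_xY/T_xW.
\]
Since $\Pic Y=0$, an equivariant map $\Phi:V\to\mathbb P(\mathsf E)$ lifts to a regular map $\tilde\Phi:Y\to\mathsf E$ whose zero locus has codimension at least two. The lift is unique up to a scalar. So $\tilde\Phi(gy)=\chi(g)g\tilde\Phi(y)$ for a character $\chi$, and $\tilde\Phi$ has no zero on $V$. In nonstandard arguments we write $\mathsf v=\lg\mathsf V(t_B)$.

\subsection{The deep cusp}

\begin{lem}\label{lem:cusp}
For every $\eta>0$ there is $\eta'>0$ such that $\nu_t\{\hgt>B^\eta\}\leq B^{-\eta'}$ for all large $B$ and all $t\in Z_B(\eta'\log B)$.
\end{lem}

\begin{proof}
Cut the Siegel set into pieces on which $a$ varies by a bounded factor. Put $\Lambda=\max(B,\hgt a)$. It suffices to bound the mass of each piece with $\hgt a\geq B^\eta$ by a fixed negative power of $\Lambda$. If this fails, we obtain a nonstandard piece with
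\[
\lg(\text{mass})=0,\qquad\lg\hgt a>0,\qquad\operatorname{dist}(t,t_B)=o(\log\Lambda).
\]
We may restrict to points $x$ that are generic over $\Q$ in a fixed $\Q$-variety $W$.

Let $P\subset G$ be the maximal parabolic subgroup attached to the simple root most contracted by $a$, and let $\mathfrak p$ be its Lie algebra. Then $a$ expands each root space outside $\mathfrak p$ by at least $(\hgt a)^c$.

\emph{Case 1: $\fl_x\subset\mathfrak p$ for generic $x$.} Then $P$ contains the stabilizer of $x$, and $W$ is tangent to the $P$-orbits. Hence $W$ lies in the fibre over the base point of an equivariant map $\Phi:V\to G/P$ defined over $\Q$.

Embed $G/P$ by Pl\"ucker coordinates on $\fm=\fg/\fn$. The base vector $e_0$ satisfies $|ae_0|\ll(\hgt a)^{-c}$, and $\chi(t_B)\geq1$ by positivity. Write $\tilde\Phi(x)=je_0$. Since $t^{-1}g_\infty x$ lies in a compact subset of $V(\R)$, we get $\lg|j|>0$. So $\prod_p\|\tilde\Phi(y)\|_p^{-1}\geq\Lambda^c$. By Lemmas~\ref{lem:mean} and~\ref{lem:volume}(2), such points have mass $\ll\Lambda^{-c}$. This is a contradiction.

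\emph{Case 2: $\fl_x\not\subset\mathfrak p$.} Let $\Delta(a)$ be the product of the eigenvalues of $\Ad a$ on $\fm$ that exceed $1$. The $M'$-part of our piece has measure $\asymp\Delta(a)^{-1}$. Discretize its $N$-part as $u=\exp(v/D)$, where $D$ is a large power of $\Lambda$ and $v\in\fn(\Z)$ satisfies $|v|\ll D$. Then
\begin{equation}\label{eq:piece}
\lg(\text{mass})\leq\lg\#\cS-\mathsf v-\lg\Delta(a)-\dim N\cdot\lg D.
\end{equation}
Here $\cS$ is a set of pairs $(x,v)$ with $t^{-1}aux$ in a fixed compact subset of $V(\R)$. For each $x$ we may take the $v$ to run over a union of cubes of side $\Lambda$. So we may assume that all pairs are generic in $W\times\fn$.

On $T_xY\oplus\fn$, use the standard norms at finite places. At infinity use
\[
|\mathrm d(t_B^{-1}aux)|+|\mathrm dv|/D.
\]
These norms are admissible. The product formula for $\omega$ shows that the total degree is $\mathsf v+\dim N\cdot\lg D$.

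For $w\in\fg$, choose $\mathrm dv$ to cancel the $\fn$-component of $\Ad(u)w$. We see that the image of $w$ in $T_xY/T_xW$ has archimedean norm at most
\[
\Lambda^{o(1)}\big(|\Ad(a)w_\fm|+|(\Ad(u)w)_\fn|\big).
\]
The image of $\fn$ therefore has nonnegative degree. Let $\bar\fl$ be the image of $\fl_x$ in $\fm$, and let $e$ be its primitive Pl\"ucker vector. It follows that $\deg(T_xY/T_xW)\geq\lg|ae|$.

Some nonzero coordinate of $e$ involves a root outside $\mathfrak p$. Hence $|ae|\gg\Delta(a)^{-1}(\hgt a)^c$. Proposition~\ref{prop:count} for $W\times\fn$ now makes the right side of \eqref{eq:piece} negative, a contradiction.
\end{proof}

\subsection{Special points}

In this subsection $\Lambda=B$. Let $\mathcal B_\theta$ be the set of $x\in V(\Q)$ such that $t_B^{-1}x\in g\operatorname{supp}\phi$ for some $g\in G(\A)$ with $\prod_v\max(1,\|g_v^{\pm1}\|)\leq B^\theta$. A nonstandard point is \emph{in the box} if it lies in $\mathcal B_\theta$ for an infinitesimal $\theta$.

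Give $T_xY$ the standard norms at finite places and the norm $|t_B^{-1}w|$ at infinity. For points in the box these norms are admissible, and $\deg T_xY=\mathsf v$. The map $\fg\to T_xY$ has adelic norm $\Lambda^{o(1)}$, since $t_B$ is central.

Let $\Sigma\subset Y_\Bbbk$ be a closed subscheme with equations $f_i$. Put
\[
\gcd\nolimits_\Sigma(x)=\prod_p\min(1,\max_i|f_i(x)|_p)^{-1}.
\]
On the box, $\lg\gcd_\Sigma$ does not depend on the equations. It changes by at most a bounded factor on passing to $\Sigma_{\rm red}$.

\begin{lem}\label{lem:gcd}
Let $\Sigma$ have codimension at least two and be defined over a finitely generated field $k_0\subset\Bbbk$. Let $\cS$ be an internal set of points in the box, generic in $V$ over $k_0$. If $\lg\gcd_\Sigma\geq\theta>0$ on $\cS$, then $\lg\#\cS<\mathsf v$.
\end{lem}

\begin{proof}
We use Noetherian induction, and may assume that $\Sigma$ is integral. Choose $f_0,f_1$ vanishing on $\Sigma$ such that some coefficient $j$ of $\mathrm df_0\wedge\mathrm df_1$ does not vanish identically on $\Sigma$. Put $\Sigma'=\Sigma\cap\{j=0\}$. By induction we may assume that $\lg\gcd_{\Sigma'}\leq\theta/2$ on $\cS$.

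At finite places, enlarge the norms by the term attached to the function $f_1/f_0$. They remain admissible. Up to a total factor $\Lambda^{o(1)}$, the covolume at $p$ grows by at least
\[
\max\big(1,\ |j(x)|_p/\max(|f_0(x)|_p,|f_1(x)|_p)\big).
\]
So the degree drops by at least $\lg\gcd_\Sigma-\lg\gcd_{\Sigma'}\geq\theta/2$. Apply Proposition~\ref{prop:count}.
\end{proof}

\begin{lem}\label{lem:dense}
An internal set $\cS$ in the box with $\lg\#\cS\geq\mathsf v$ lies in no proper closed $\Bbbk$-subvariety of $V$.
\end{lem}

\begin{proof}
Let $W$ be a minimal closed $\Bbbk$-subvariety containing such a set. By Proposition~\ref{prop:count} and saturation, we may assume that $\deg T_xW\geq\mathsf v$ on $\cS$. Then $\fg/\fl_x$ has degree at most zero, so $\fl_x$ has height $\Lambda^{o(1)}$. By pigeonholing we may take $\fl_x=\fl$ constant. By minimality it is then constant on the smooth locus of $W$.

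Thus $\fl$ is the Lie algebra of the connected stabilizer $J$ of $W$. The group $J$ has a dense orbit in $W$ and contains the stabilizers of its points. Hence $W$ is a fibre of an equivariant map $\Phi:V\to G/J\subset\mathbb P(\mathsf E)$, defined over a finitely generated field $k_0\subset\Bbbk$.

Suppose $W\neq V$. The span of the coordinates of $\tilde\Phi$ contains a nonzero $G$-stable subspace of positive $Z_0$-weight. This subspace has no common zero on $V$, and its coefficients lie in $\Bbbk$. So $\lg|\tilde\Phi(x)|_\infty\geq c$ on the box. On $W$, the vector $\tilde\Phi(x)$ is a multiple of a fixed $\Bbbk$-vector. The product formula gives $\lg\gcd_\Sigma(x)\geq c$, where $\Sigma=\{\tilde\Phi=0\}$.

Choose $\gamma\in G(\Bbbk)$ generic over $k_0$. By minimality we may assume that all points of $\cS$ are generic in $W$ over $k_0(\gamma)$. The points of $\gamma\cS$ are then in the box and generic in $V$ over $k_0$. They have the same $\lg\gcd_\Sigma$, since $\Sigma$ is $G$-stable. This contradicts Lemma~\ref{lem:gcd}.
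\end{proof}

Call $x$ \emph{$\theta$-special} if $T_xY$ has a nonzero quotient of covolume at least $B^{-\theta}$.

\begin{lem}\label{lem:special}
There is $\theta>0$ such that, for large $B$, at most $\mathsf V(t_B)B^{-\theta}$ points of $\mathcal B_\theta$ are $\theta$-special.
\end{lem}

\begin{proof}
Otherwise there is a set $\cS$ in the box, with $\lg\#\cS\geq\mathsf v$, on which $T_xY$ has a nonzero quotient of degree at most zero. By Minkowski's theorem, $T_x^*Y$ contains a line of nonnegative degree. Its image in $\fg^*$ is spanned by a $\Bbbk$-vector $\zeta$, which we may take to be independent of $x$.

By Lemma~\ref{lem:dense}, $\zeta$ kills the Lie algebra of every stabilizer on $V$. So there is a $1$-form $\omega_\zeta$ on $V$ with $\omega_\zeta(wy)=\zeta(w)$ for all $w\in\fg$.

We claim that $\omega_\zeta$ has a pole on $Y$. The $\zeta$ for which $\omega_\zeta$ exists and is regular form a $G$-stable subspace of $\fg^*$. If it is nonzero, then over $\bar\Bbbk$ it contains the dual of a quotient $\mathfrak s$ of $\fg$ that is simple or one-dimensional. Let $\Omega$ be the corresponding regular $\mathfrak s$-valued form.
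\begin{itemize}
\item If $\mathfrak s$ is simple, the representation $\varrho$ of $G$ on $\mathfrak s$ descends to a function on $V$ with $\mathrm d\varrho=\operatorname{ad}(\Omega)\varrho$. Comparing pole orders shows that $\varrho$ is regular on $Y$. It is $Z_0$-invariant, hence constant. This is absurd.
\item If $\dim\mathfrak s=1$, then $\Omega=\mathrm df+\sum c_i\,\mathrm dz_i/z_i$. Here $f$ comes from a homomorphism $G\to\mathbb G_a$, and the $z_i$ are the equations of the geometric boundary divisors. Regularity forces all $c_i=0$ and $f$ to be regular. As $f$ is $Z_0$-invariant, $\Omega=0$. This is again absurd.
\end{itemize}

Write $\omega_\zeta=\tilde\omega/z$, where $z$ is a nonconstant equation of the polar divisor. The form $\omega_\zeta$ has no zero divisor, because $\omega_\zeta(wy)$ is constant. So the zero scheme $\Sigma$ of $\tilde\omega$ has codimension at least two. Since $z$ has positive weight, $\lg\|\tilde\omega(x)\|_\infty\geq c$ on $\cS$. But $\tilde\omega(x)$ spans a line of nonnegative degree, so $\lg\gcd_\Sigma(x)\geq c$. This contradicts Lemmas~\ref{lem:dense} and~\ref{lem:gcd}.
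\end{proof}

\subsection{The initial bound}

Define
\[
\err_t(r,\ell)=\sup_{Q,\mathcal E}\ \nu_t\{(g,x):\hgt(g)>e^\ell\ \text{ or }\ x\bmod Q\in\mathcal E\}.
\]
The supremum is over $Q\leq e^r$ and subsets $\mathcal E\subset V(\Z/Q)$ of density at most $e^{-\ell}$.

\begin{prop}\label{prop:initial}
There is $\eta>0$ such that, for every $\varepsilon>0$,
\[
\err_t(\eta\log B,\varepsilon\log B)\longrightarrow0
\]
as $B\to\infty$, uniformly for $t\in Z_B(\eta\log B)$.
\end{prop}

\begin{proof}
Let $\eta_0$ be small compared with the $\theta$ of Lemma~\ref{lem:special}, and put $d=\dim Y$. Suppose that $g\in\mathfrak F$, that $\hgt(g)$ and $Q$ are at most $B^{\eta_0}$, and that $t\in Z_B(\eta_0\log B)$. We claim that for each residue class $x_1$ and each $\varepsilon'>0$,
\begin{equation}\label{eq:class}
\#\{x\equiv x_1\bmod Q:\phi(t^{-1}gx)\neq0\}\ll_{\varepsilon'}\mathsf V(t)Q^{-d}B^{\varepsilon'}.
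\end{equation}

All these points lie in $\mathcal B_\theta$, and the $\theta$-special ones are negligible. If the claim fails, take a nonstandard counterexample consisting of non-special points and filling a variety $W$. Apply Lemma~\ref{lem:count} to the coordinates of $x$, of $(x-x_1)/Q$, and of a rational approximation to $t^{-1}g_\infty x$. If $W=V$, the degree is at most $\lg(\mathsf V(t)Q^{-d})$. If $W\neq V$, it is at most $\mathsf v-\theta+O(\eta_0)$, which is smaller. This proves \eqref{eq:class}.

Take $\varepsilon'$ small compared with $\varepsilon$. Summing \eqref{eq:class} over $\mathcal E$ treats the residue classes. Integrating the case $Q=1$ treats the region $B^\varepsilon<\hgt\leq B^{\eta_0}$. Lemma~\ref{lem:cusp} treats the rest, once $\eta\leq\eta_0$ is small enough.
\end{proof}

\section{Height integrals II: Hecke operators}\label{sec:hecke}

\subsection{Families of arcs}

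We fix finitely many triples $(Y_i,z_i,g_i)$, $1\leq i\leq s$, over a large totally imaginary Galois number field $E$. Here $Y_i$ is smooth, $\{z_i=0\}$ is a smooth geometrically irreducible divisor, and $g_i:\{z_i\neq0\}\to G$ is a morphism. They are of two kinds.
\begin{itemize}
\item For each geometric boundary divisor, take an \'etale neighbourhood $Y_i\to Y$ of its generic point, with $z_i$ its equation and with $g_i(y)x_0$ equal to the image of $y$. Such a $g_i$ exists by Steinberg's theorem. Indeed $H$ is connected, and the fraction field of the strict henselization has cohomological dimension one.
\item Choose one-parameter subgroups generating $\bar H$. For each, take $Y_i=\A^1$, with $g_i(z)=\lambda(z)^{\pm1}$ in the multiplicative case and $g_i(z)=\exp(w/z)$ in the additive case.
\end{itemize}

\begin{lem}\label{lem:pole}
Let $\mathsf F\subset\bar\Q[G]^{Z_0}$ be stable under left and right translation and contain a nonconstant function. Then $f\circ g_i$ has a pole along $z_i=0$ for some $f\in\mathsf F$ and some $i$.
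\end{lem}

\begin{proof}
If there is no pole for the second kind, the elements of $\mathsf F$ are right $H$-invariant. They then descend to $V$. If there is no pole for the first kind, they extend to $Y$. So they lie in $\bar\Q[Y]^{Z_0}$ and are constant.
\end{proof}

Call a large prime $p$ \emph{usable} if it splits completely in $E$ and has a prime factor $(\varpi)$ with $\varpi\equiv1$ modulo a fixed, sufficiently divisible integer. These primes have positive density. Choose $\varpi$ with all conjugates of comparable size, and use $(\varpi)$ to embed $E$ in $\Q_p$.

Given $i$ and $p$, let
\[
a=g_i(y)\in G(\Q_p),\qquad\text{with $y$ uniform in }\{y\in Y_i(\Z_p):v_p(z_i(y))=1\}.
\]
Then $\|a^{\pm1}\|_p\leq p^C$. The valuations of the characters of $G$ at $a$ define a cocharacter of $G/G'$ that depends only on $i$. Lift it to a cocharacter $\lambda_i$ of a maximal torus of $M$. Then $\gamma=\mathrm N_{E/\Q}\lambda_i(\varpi)\in G(\Q)$ lies in $K_{p'}$ for all primes $p'\neq p$.

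Choose $t_p\in Z(\R)^0$ congruent to $\gamma$ modulo $M'(\R)$. It has distance $O(\log p)$ from the identity. By construction $\hat a=t_pa$ lies in $KG'(\A)\gamma\subset\mathbf G$.

Let $w_p$ be the density of the law of $kax_0$, with $k$ uniform in $K_p$, with respect to $|\omega|_p/\vol V(\Z_p)$. It is $K_p$-invariant and supported on $Y(\Z_p)$, and
\begin{equation}\label{eq:w}
0\leq w_p\ll p,\qquad\int w_p|\omega|_p=(1+O(1/p))\vol Y(\Z_p).
\end{equation}

For a tuple $\bp$ of distinct usable primes, each assigned an index $i$, we write $\hat a$, $t_\bp$, $w_\bp$ and $K_\bp$ for the corresponding products. The random factors of $\hat a$ are independent.

\begin{lem}\label{lem:insert}
For a bounded $K$-invariant function $\Xi$ on $\cM$,
\[
\nu_t(\Xi w_\bp)=\int_{\{y_p\in V(\Z_p)\text{ for }p\in\bp\}}\E\,\Xi(\hat a\,h\,m)\ \mathrm d\nu_{t/t_\bp}(m),
\]
where $h\in K_\bp$ is uniform subject to $h_py_p=x_0$ for $p\in\bp$.
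\end{lem}

\begin{proof}
It suffices to treat one prime and one value of $a$. By Lang's theorem $V(\Z_p)=K_px_0$. The restriction of $\mathsf m$ to $\{y_p\in K_px_0\}$ is the $K_p$-average of a measure $\mathsf m_0$ on $\{y_p=x_0\}$.

Choose an open subgroup $K_1\subset K_p\cap a^{-1}K_pa$. The element $\hat a$ preserves $\mathsf m$ and carries $\{y_p\in K_1x_0\}$ onto $\{y_p\in aK_1x_0\}$. Averaging over $K_p$ gives
\[
\int_{K_p}(k\hat a)_*\mathsf m_0\,\mathrm dk=|\chi_\omega(a)|_p\,\frac{\vol(K_px_0)}{\vol(K_pax_0)}\ \mathsf m|_{\{y_p\in K_pax_0\}}.
\]
The product formula gives $|\chi_\omega(a)|_p=\mathsf V(t_p)^{-1}$. Now integrate $\Xi\phi_t$.
\end{proof}

\subsection{Bounds for the operators}

A function $\Phi$ on $\cQ$ has \emph{complexity at most $\mathsf R$}, where $\mathsf R\geq2$, if it satisfies three conditions: $|\Phi|\leq1$; it is $K(Q)$-invariant for some $Q\leq\mathsf R$; and it is $\mathsf R$-Lipschitz under left translation by $G'(\R)$. Write $\bar\Phi(z)$ for its mean over the $G'(\A)$-orbit of $z$.

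\begin{prop}\label{prop:hecke}
Let $\bq=(q_1,\dots,q_s)$ be distinct usable primes, with $q_i$ assigned the index $i$, and put $q=\min q_i$. Suppose that $\Phi$ has complexity at most $\mathsf R$, that $\bar\Phi=0$, and that $\hgt z\leq\mathsf R$. Then
\[
\E_{k\in K_\bq}\big|\E_{a,\,k'\in K'_\bq}\Phi(\hat a\,k'k\,z)\big|\ll\mathsf R^Cq^{-c}.
\]
\end{prop}

\begin{proof}
We may assume that $\mathsf R$ is at most a small power of $q$. We use the following observation twice. Let $f$ run over a fixed lattice of functions on $Y_i$ or $G\times Y_i$, with poles only along $z_i=0$. Suppose that $f$ has a pole and has size at most $q^c$. Its leading polar coefficient is then nonzero modulo $\varpi$, so it vanishes with probability $O(1/q_i)$.

Put $N_1=[G,N]$. Write $\Phi=\Phi_1+\Phi_2$, where $\Phi_1$ is the average of $\Phi$ over $N_1(\A)/N_1(\Q)$.

\emph{The function $\Phi_1$.} We have $G/N_1=M\times\mathbb G_a^e$, and $t_\bq$ is central in this group. So our operator preserves complexity. Balls of radius $\delta$ at level $Q$ and height at most $\mathsf R$ have measure $\gg(\delta/\mathsf R)^C$. It therefore suffices to prove the bound in $L^2$ on each $G'(\A)$-orbit.

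Let $M_j$ be a $\Q$-simple factor of $M'$. By Lemma~\ref{lem:pole}, for some $i$ the image of $a$ in $M_j^{\rm ad}(\Q_{q_i})$ is non-integral with probability $1-O(1/q)$. In that case $ak'a^{-1}$ is non-integral for all but a proportion $O(1/q)$ of $k'\in M_j(\Z_{q_i})$. On the orthogonal complement of the $M_j(\A)$-invariants, spherical matrix coefficients at non-integral elements are $O(q^{-c})$, uniformly in the prime (\cite{Clo} and \cite[Section 3]{GMO}). Expanding the square of the norm gives the bound on this complement.

On the $M'(\A)$-invariants, use Fourier expansion, truncated at frequencies of size $q^c$. A nonzero frequency is a homomorphism $f:G\to\mathbb G_a$, and the operator multiplies it by $\prod_i\E\,\psi_{q_i}(f(a))$. Here $\psi_{q_i}$ is the standard additive character. By Lemma~\ref{lem:pole}, some $f\circ g_i$ has a pole, of order $j\geq1$ say. Use $z_i$ as an \'etale coordinate, and average over its digit at $q_i^j$. Wherever the leading coefficient is a unit, the result is $0$ if $j\geq2$ and $O(1/q)$ if $j=1$.

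\emph{The function $\Phi_2$.} Put $z'=\hat akz$, and average only over $v\in\prod_iN(\Z_{q_i})\subset K'_\bq$. We have
\[
\Phi_2(\hat avkz)=\Phi_2(c(v)z'),\qquad c(v)=v^{-1}ava^{-1}\in\prod_iN_1(\Q_{q_i}).
\]
Write $z'=\kappa g$ with $\kappa\in K$ and $g\in\mathfrak F$. Let $\delta$ be a small negative power of $q$, and suppose that $\hgt g\leq1/\delta$. The function $n\mapsto\Phi_2(\kappa gn)$ has mean zero on a nilmanifold for $N_1$. Its level and Lipschitz constant are at most $(\mathsf R/\delta)^C$. By strong approximation on coefficients, $\kappa^{-1}c(v)\kappa$ is a periodic polynomial sequence of bounded degree on this nilmanifold.

Apply the quantitative Leibman theorem \cite[Theorem 8.6]{GT} on cubes whose side tends to infinity. The average is at most $\delta$, unless there is an integral homomorphism $0\neq\zeta:N_1\to\mathbb G_a$ of size at most $(\mathsf R/\delta)^C$ with
\begin{equation}\label{eq:obstruction}
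\zeta(\kappa_{q_i}^{-1}c(v)\kappa_{q_i})\in\Z_{q_i}\qquad\text{for all $i$ and all }v\in N(\Z_{q_i}).
\end{equation}

Taking linear terms in $v$, this implies that $\zeta(\Ad(\kappa^{-1})(\Ad a-1)w)$ is integral for all integral $w\in\fn$. Consider the functions $g\mapsto\zeta(\Ad(\kappa^{-1})(\Ad g-1)w)$ as $\kappa$ and $w$ vary. Together with the constants, they span a space as in Lemma~\ref{lem:pole}, since $\zeta\neq0$ on $[\fg,\fn]$. By the opening observation, \eqref{eq:obstruction} has probability $O(1/q)$ for each $\zeta$, when $\kappa$ is uniform and independent of $a$.

It remains to compare with the actual law of $\kappa$. The identity $c(v_1v_2)=v_2^{-1}c(v_1)v_2\,c(v_2)$ shows that \eqref{eq:obstruction} depends on $\kappa$ only modulo $N$. Thus, for fixed $a$, we can bound the bad event on $\cQ$ modulo $N(\A)$. There $\hat a$ preserves measure and commutes with $M'(\R)$. The unit neighbourhood of $Kz$ has measure $\gg\mathsf R^{-C}$. So the probability of the bad event is at most $\mathsf R^C$ times the measure of its unit neighbourhood. On average over $a$, this is
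\[
\ll\mathsf R^C\big(\delta^c+(\mathsf R/\delta)^Cq^{-1}\big).
\]
Taking the exponent of $\delta$ small enough proves the proposition.
\end{proof}

\section{Equidistribution}\label{sec:equi}

\subsection{An entropy lemma}

\begin{lem}\label{lem:entropy}
Let $\mathsf A,\mathsf B$ be finite probability spaces and let $J\geq2$. Let $\mathsf a_1,\dots,\mathsf a_J\in\mathsf A$, $\mathsf b_1,\dots,\mathsf b_J\in\mathsf B$ and $\mathsf u$ be random variables. Assume that their joint law is invariant under permuting the $\mathsf a_i$, and under permuting the $\mathsf b_i$. Assume that the law of the two lists given $\mathsf u$ has expected relative entropy at most $\mathsf d$ with respect to the product measure.

For each value of $\mathsf u$, let $\mathsf K=\mathsf K_0+\mathsf K_1$ be a real function on $\mathsf A\times\mathsf B$ with $|\mathsf K|\leq1$ and $|\mathsf K_1|\leq\sigma$. Assume that
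\[
|\E_{\mathsf A\times\mathsf B}\,\mathsf K_0(\mathsf a,\mathsf b)f(\mathsf a)f'(\mathsf b)|\leq\lambda\qquad\text{whenever }|f|,|f'|\leq1.
\]
Suppose that $\sigma'=\sigma+\lambda^{1/2}<1$. Then
\[
|\E\,\mathsf K(\mathsf a_1,\mathsf b_1)|\ll\frac{1+\mathsf d/J}{\log(1/\lambda)}+\sigma'+\frac{\sqrt{\mathsf d}}J.
\]
If $\mathsf K\geq0$, the last two terms can be replaced by $(1+\mathsf d/J^2)/\log(1/\sigma')$.
\end{lem}

\begin{proof}
Let $d_j$ be the expected relative entropy of $\mathsf b_1$ given $\mathsf u,\mathsf a_1,\dots,\mathsf a_j$. Superadditivity and symmetry give $d_J\leq\mathsf d/J$. The difference $d_{j+1}-d_j$ is the conditional mutual information $I$ of $\mathsf a_{j+1}$ and $\mathsf b_1$. So $I\ll\mathsf d/J^2$ for some $j\leq J/2$.

Condition on $\mathsf u,\mathsf a_1,\dots,\mathsf a_j$. Let $f,f'$ be the conditional densities of $\mathsf a_{j+1}$ and $\mathsf b_1$. Both have expected relative entropy $O(\mathsf d/J)$. Hence the event $\max(f(\mathsf a_{j+1}),f'(\mathsf b_1))>\lambda^{-1/4}$ has probability $\ll(1+\mathsf d/J)/\log(1/\lambda)$. Set $\mathsf K$ equal to zero on this event.

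The truncated kernel has mean at most $\sigma'$ in absolute value under the product of the conditional marginals. Pinsker's inequality now gives the first bound. If $\mathsf K\geq0$, the variational inequality for relative entropy gives
\[
u\,\E\,\mathsf K\leq I+\log(1+e^u\sigma')\qquad(u>0)
\]
for the truncated kernel. Take $u=\log(1/\sigma')$.
\end{proof}

\subsection{The inductive step}

\begin{prop}\label{prop:step}
Let $\eta$ be sufficiently small and let $B$ be large. Suppose that $t\in Z_B(\eta\log B)$, that $1\leq\ell\leq r\leq\eta\log B$, and that $\kappa=\ell/r$ is sufficiently small. Let $\mathsf e$ be the supremum of $\err_{t'}(r,\ell)$ over all $t'$ within distance $\kappa^{1/2}r$ of $t$.
\begin{enumerate}
\item If $\ell\geq\kappa^{-5/4}$, then $\err_t(\ell,\kappa^{6/5}\ell)\leq\mathsf e+O(|\log\kappa|^{-1/2})$.
\item If $\ell\leq\kappa^{-5/4}$, then $|\nu_t(\Psi)|\leq\mathsf e+O_\Psi(|\log\kappa|^{-1/2})$ for every real $K$-invariant Lipschitz function $\Psi$ on $\cQ$ with mean zero and $|\Psi|\leq1$.
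\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the test function.} In case (2), put $\Xi=\Phi=\Psi$. Then $\bar\Phi=0$.

In case (1), put $\ell'=\kappa^{6/5}\ell$, so that $\ell'\geq\kappa^{-1/20}$. Fix $Q\leq e^\ell$ and $\mathcal E\subset V(\Z/Q)$ of density at most $e^{-\ell'}$. Remove from $\mathcal E$ the fibres of $\pi$ in which it has density greater than $e^{-\ell'/2}$. By Lemmas~\ref{lem:mean} and~\ref{lem:volume}, these fibres have mass $O(e^{-\ell'/2}+B^{-c})$. Let $\Xi$ be the indicator function of the event in the definition of $\err_t(\ell,\ell')$.

Fix the value of $y\bmod Q$. Then $\Xi$ becomes the indicator function of a $K(Q)$-invariant subset of $\cQ$. In each $G'(\A)$-orbit, the unit neighbourhood of this subset has measure $\ll e^{-c\ell'}$. To see this, treat heights above and below $e^{c\ell'}$ separately. So $\Xi\leq\Phi$ for a function $\Phi\geq0$, depending on $y\bmod Q$, of complexity $O(e^\ell)$ and with $\bar\Phi\ll e^{-c\ell'}$.

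\emph{Step 2: inserting primes.} Put $\mathsf L=\kappa^{-1/10}$. For $1\leq j\leq2s$, consider the usable primes with
\[
\ell\,\mathsf L^{1+(2j-1)/(4s)}\leq\log p\leq\ell\,\mathsf L^{1+2j/(4s)}.
\]
In each range $\sum1/p\gg|\log\kappa|$. Let $\bp$ consist of one prime from each of the first $s$ ranges, and $\bq$ of one prime from each of the last $s$ ranges. In both tuples the indices are $1,\dots,s$.

Let $\mathsf W$ be the average of $w_\bp w_\bq$, each prime being weighted by its reciprocal. Expanding the square and using \eqref{eq:w} and Lemma~\ref{lem:volume}(1) gives
\[
\mathsf P((\mathsf W-1)^2\phi_t)\ll|\log\kappa|^{-1}.
\]
So we may replace $\nu_t(\Xi)$ by $\nu_t(\Xi\mathsf W)$.

Divide the primes of each dyadic interval $[P,2P]$ into at most $P^{1/4}$ cells, on which $t_p$ varies by $O(P^{-c})$. Cells with fewer than $P^{1/2}$ primes are negligible. Fix one of the remaining cells in each range.

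Apply Lemma~\ref{lem:insert}. Since $\phi_\infty$ is smooth, the measures $\nu_{t/(t_\bp t_\bq)}$ may be replaced by a single $\nu_{t'}$, with error $O(e^{-c\mathsf L\ell})$. Here $t'$ has distance $O(\mathsf L^2\ell)\leq\kappa^{1/2}r$ from $t$.

\emph{Step 3: the kernel.} Choose a fixed $e$ with $aK_p(p^e)a^{-1}\subset K_p$ for all our $a$. Let $\mathsf A$ be the space of pairs $\mathsf a=(\bp,x)$, with $\bp$ in the chosen cells and $x$ uniform in $\prod_{p\in\bp}V(\Z/p^e)$. Define $\mathsf B$ in the same way for $\bq$. Put
\[
\Phi_{\mathsf a}(z)=\E\,\Phi(\hat ahz),\qquad\text{where }hx=x_0.
\]
For $g\in\mathfrak F$ with $\hgt g\leq e^\ell$, let $\mathsf K(\mathsf a,\mathsf b)=(\Phi_{\mathsf a})_{\mathsf b}(g)$. The integrand in Lemma~\ref{lem:insert} equals this kernel in case (2), and is at most this kernel in case (1). Decompose $\mathsf K=\mathsf K_0+\mathsf K_1$ according to $\Phi=\Phi^0+\bar\Phi$.

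We claim that $\mathsf K_0$ satisfies the hypothesis of Lemma~\ref{lem:entropy} with $\lambda=e^{-c\mathsf L\ell}$. By Cauchy--Schwarz it suffices to bound
\[
\E_{\mathsf a,\mathsf a',\bq}\big|\E_{a,\,k\in K_\bq}(\Phi^0_{\mathsf a}\Phi^0_{\mathsf a'})(\hat akg)\big|.
\]
The product has complexity at most $(\max\bp\bp')^C$, a very small power of $\min\bq$. By Proposition~\ref{prop:hecke} we may replace it by its mean over a $G'(\A)$-orbit $\mathcal O$ depending only on $g$ and $\bq$.

The tuples $\bp,\bp'$ are disjoint except with probability $O(e^{-\mathsf L\ell/2})$. In that case $\Phi^0_{\mathsf a'}$ is $K'_\bp$-invariant, so the mean is at most
\[
\int_{\mathcal O}\big|\E_{k'\in K'_\bp}\Phi^0_{\mathsf a}(k'z)\big|\,\mathrm dz.
\]
When $x$ is uniform, $h$ is uniform in $K_\bp$. A second application of Proposition~\ref{prop:hecke} proves the claim, after discarding the $z$ of height greater than $e^{c\mathsf L\ell}$.

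\emph{Step 4: entropy.} Put $J=\lfloor\kappa^{-3/4}\rfloor$. Choose $\bp_1,\dots,\bp_J$ and $\bq_1,\dots,\bq_J$ independently from the cells. Let $Q_1$ be the product of the $e$-th powers of all these primes. Then $\log Q_1\ll J\mathsf L^2\ell\leq\kappa^{1/20}r$, so $Q_1\leq e^r$.

Take $(g,x)$ according to $\nu_{t'}$, and discard the following events.
\begin{itemize}
\item A prime is repeated, or $x\notin V(\Z_p)$ for some $p\mid Q_1$. This has mass $O(\kappa)$, by Lemma~\ref{lem:volume}.
\item We have $\hgt g>e^\ell$, or the class of $x$ modulo $Q_1$ has more than $e^\ell\nu_{t'}(1)/\#V(\Z/Q_1)$ mass. Such classes have density at most $e^{-\ell}$, so this has mass at most $\mathsf e$.
\end{itemize}
If the remaining mass is less than $\kappa$, we are done. Otherwise normalize it to a probability measure. The lists $\mathsf a_i=(\bp_i,x)$ and $\mathsf b_i=(\bq_i,x)$ then have density $O(e^\ell/\kappa)$ with respect to the product measure.

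Let $\mathsf u$ record $x\bmod Q$, and also $g$ up to distance $e^{-C\mathsf L^2\ell}$. It determines the kernel up to a negligible error, and takes $e^{O(\mathsf L^2\ell)}$ values. So Lemma~\ref{lem:entropy} applies with $\mathsf d\ll\mathsf L^2\ell$. We have
\[
\frac{1+\mathsf d/J}{\log(1/\lambda)}\ll\kappa^{1/10},\qquad\frac{\mathsf d}{J^2}\ll\kappa^{13/10}\ell.
\]
In case (1), $\log(1/\sigma')\gg\ell'$, and the second bound of the lemma gives $O(\kappa^{1/20})$. In case (2), the first bound gives $O(\kappa^{1/40})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
Fix a small $\eta$ and a small $\kappa_0$. Start from $r_0=\eta\log B$ and $\ell_0=\kappa_0r_0$. As long as $\ell_j\geq\kappa_j^{-5/4}$, put
\[
r_{j+1}=\ell_j,\qquad\kappa_{j+1}=\kappa_j^{6/5},\qquad\ell_{j+1}=\kappa_{j+1}r_{j+1}.
\]
The process stops, and $\ell_j\geq1$ throughout. Apply Proposition~\ref{prop:step}(1) at each step, and part (2) at the end.

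The distances $\kappa_j^{1/2}r_j$ sum to less than $\eta\log B$. Also $\sum_j|\log\kappa_j|^{-1/2}\ll|\log\kappa_0|^{-1/2}$, whatever the number of steps. By Proposition~\ref{prop:initial},
\[
\limsup_{B\to\infty}|\nu_{t_B}(\Psi)|\ll_\Psi|\log\kappa_0|^{-1/2}.
\]
Hence $\nu_{t_B}(\Psi)\to0$ for every $\Psi$ as in Proposition~\ref{prop:step}(2).

Now take the periodization on $\cQ$ of a smooth $K$-invariant bump function of integral one, supported near the identity of $G'(\R)$. Its $\nu_{t_B}$-integral has the limit given in Proposition~\ref{prop:mass}. Since $t_B$ is central, this integral unfolds to the normalized sum in the theorem, with $\phi$ replaced by its convolution with the bump function. Convolution does not change the right-hand side. These convolutions approximate $\phi$ uniformly with controlled support, so the theorem follows by positivity.
\end{proof}

\section{Campana points}\label{sec:descent}

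We return to the setting of Theorem~\ref{theo:main}. The class $-K_X$ is big \cite[Theorem 1.2]{FZ}. A wedge of vector fields from $\fg$ shows that $-K_X-\sum D_\alpha$ is effective. Hence $L$ is big.

\subsection{Torsors and their coverings}

Let $T$ be the torus with $\widehat T=\Pic\bar X$. Let $\cT$ run over the finitely many universal torsors over $X$ that have adelic points. Each point of $X(F)$ lifts to exactly one of them, uniquely up to $T(F)$. Each $\bar\cT$ has trivial Picard group and only constant units \cite{CTS}.

A connected central extension $\tilde G$ of $G$ by $T$ acts on $\cT$ \cite[Th\'eor\`eme 2.7]{Cao}. It is good, and it has a dense orbit $V$ over $U$ with stabilizer $H$. Functions on $\bar\cT$ of a given weight are the sections of the corresponding line bundle. So $\cT$ is a cone, with $\chi_\omega=-K_X$. Every $\xi$ in the interior of $\Eff(X)^\vee$ is positive.

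Write $\pi=(s_\alpha)$ for the boundary equations on $\cT$. Let $m:R\to R$ be the map $(z_\alpha)\mapsto(z_\alpha^{m_\alpha})$, and let $w$ be the number of rational points in its kernel. For $\sigma\in R(F)/m$ put
\[
Y_\sigma=\Big\{(u,z)\in\cT\times\prod_\alpha R_{F_\alpha/F}\A^1:\ s_\alpha(u)=\sigma_\alpha z_\alpha^{m_\alpha}\Big\}.
\]
Each point of $V(F)$ lifts to exactly one $Y_\sigma$, in $w$ ways.

\begin{lem}\label{lem:cover}
Each $Y_\sigma$ is a cone with stabilizer $H$. Every $\xi$ in the interior of $\Eff(X)^\vee$ is positive for it, and $\mathsf V(t_B)=B^{\langle L,\xi\rangle}$.
\end{lem}

\begin{proof}
The map $Y_\sigma\to\cT$ is finite and flat, and $Y_\sigma$ is smooth by the normal crossings hypothesis. The group $\tilde G\times_{R,m}R$ is connected by Lemma~\ref{lem:structure}. It is good, and it acts with a dense orbit and stabilizer $H$. Geometrically this orbit is the product of $\bar R$ and a fibre of $\pi$. So it has trivial Picard group, and its units are monomials in the geometric coordinates $z_i$.

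It remains to see that each $z_i$ has prime divisor. That divisor is reduced, by normal crossings if the multiplicity exceeds one, and by generic \'etaleness otherwise. The open part of $\{s_i=0\}\subset\bar\cT$ maps equivariantly onto the torus of the other coordinates. The corresponding kernel in $\tilde G$ is connected, so the fibres are irreducible. Extracting roots of the other coordinates therefore preserves irreducibility.

Finally, functions on $\bar Y_\sigma$ are generated by those on $\bar\cT$ and the $z_i$. This gives positivity, for the maximal split torus above $T$. The gauge form is the pullback of $\omega$ divided by $\prod z_i^{m_i-1}$, and has weight $L$.
\end{proof}

Put $\mathfrak a=\operatorname{Hom}(\Pic X,\R)$. Let $a\mapsto e^a\in T(F_\infty)$ be the diagonal embedding with $|\chi(e^a)|=e^{\langle\chi,a\rangle}$.

\begin{lem}\label{lem:tail}
Let $\Omega\subset\cT(\A)$ be compact. Uniformly for $a\in\mathfrak a$,
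\[
\#\{u\in V(F)\cap e^a\Omega:\delta_\epsilon(u)=1\}\ll e^{\langle L,a\rangle}.
\]
The implied constant can be made arbitrarily small in either of two ways: by omitting finitely many classes $\sigma$, or by restricting the archimedean part of $\Omega$ to a small neighbourhood of $\cT\setminus V$.
\end{lem}

\begin{proof}
Thicken $\Omega$ by a small neighbourhood of the identity in $\tilde G(\A)$. By Lemma~\ref{lem:mean}, the count is $\ll\sum_n\rho_\infty(n)\prod_{v<\infty}\rho_v(n)$. We may take each $\rho_v$ to be a function of the ideal $\fn$. For almost all $v$, it is the fibre integral of $\delta_{\epsilon,v}1_{\cT(\mathcal O_v)}$.

Put $\|\fn\|=\prod_\alpha\mathrm N\fn_\alpha^{1/m_\alpha}$. Then $\rho_v(\fn)/\|\fn\|$ is comparable to the mass of the points with ideal $\fn$ for the measure $\delta_{\epsilon,v}\prod|s_\alpha|_v^{-\epsilon_\alpha}|\omega|_v$. This measure is locally finite, since the pair is klt. For almost all $v$, normal crossings show that each residue class has mass $O(q_v^{-\dim\cT})$.

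As in \eqref{eq:local}, $\rho_v(1)=1+O(q_v^{-2})$, and $\rho_v(\mathfrak p^{m_\alpha})=1+O(q_v^{-1/2})$ for $\mathfrak p$ of degree one in $F_\alpha$. All other ideals have total mass $O(q_v^{-1-c})$. Hence $\prod_v\rho_v$ is the Dirichlet convolution of the indicator function of $m$-th powers with a function $h$ satisfying $\sum|h(\fd)|/\|\fd\|<\infty$.

A multiplicative box of bounded size in $R(F_\infty)$ contains $O(1)$ generators of each ideal. So the sum of $\prod_v\rho_v$ over such a box about $n$ is $\ll\prod_\alpha|n_\alpha|_\infty^{1/m_\alpha}$. After one more thickening $\Omega'$, the count is therefore
\[
\ll e^{\langle L,a\rangle}\sum_\fd\frac{|h(\fd)|}{\|\fd\|}\int_{\Omega'_\infty}\prod_\alpha|s_\alpha|^{-\epsilon_\alpha}|\omega|.
\]
Each $\fd$ gives finitely many classes $\sigma$, and $\cT\setminus V$ is an invariant closed null set. All the assertions follow.
\end{proof}

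Define a positive measure on $\cT(\A)$ by
\[
\mu_\cT=\frac1w\sum_{\sigma\in R(F)/m}(Y_\sigma\to\cT)_*\Big(\sum_{\beta\in\Br Y_\sigma/\Br F}e_\beta\,\tau_{Y_\sigma}\Big).
\]
The pullback of $\delta_\epsilon$ to $Y_\sigma(\A)$ is continuous. Let $\varphi\in C_c(\cT(\A))$, and let $\xi$ be interior to $\Eff(X)^\vee$. Theorem~\ref{thm:cone} and Lemmas~\ref{lem:cover} and~\ref{lem:tail} give
\begin{equation}\label{eq:box}
B^{-\langle L,\xi\rangle}\sum_{u\in V(F)}\delta_\epsilon(u)\varphi(t_B^{-1}u)\longrightarrow\mu_\cT(\delta_\epsilon\varphi)<\infty.
\end{equation}

\subsection{Proof of Theorem~\ref{theo:main}}

A multiple of $L$ becomes trivial on $\cT$. So $\mathsf H$ extends to a continuous function on $\cT(\A)$ with $\mathsf H(tu)=|L(t)|\mathsf H(u)$. Give $T(\A)$ its Tamagawa measure, and write $T(\A)/T(F)=[T]^1\times\mathfrak a$. Represent $[T]^1$ by a relatively compact set. Choose a product function $\psi\geq0$ in $C_c(\cT(\A))$ with $\int_{T(\A)}\psi(t^{-1}u)\,\mathrm dt=1$ for all $u$. The contribution of $\cT$ to the counting function is
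\[
\int_{[T]^1}\int_{\mathfrak a}\ \sum_{u\in V(F),\ \mathsf H(u)\leq B}\delta_\epsilon(u)\,\psi(t^{-1}e^{-a}u)\ \mathrm da\,\mathrm dt.
\]

The base locus of an effective class $D$ is $G$-stable, so it misses $U$. By the product formula, the inner sum vanishes unless $\langle D,a\rangle\geq-C_D$. It also vanishes unless $\langle L,a\rangle\leq\log B+C$. Since $L$ is big, these conditions force $|a|\ll\log B$.

Fix $a_0$ with $\langle L,a_0\rangle=1$, and write $a=\xi\log B+sa_0$ with $\langle L,\xi\rangle=1$. The Jacobian is $(\log B)^{b-1}$. On the support, $\xi$ is bounded and $s\leq C$. By Lemma~\ref{lem:tail}, the inner sum is $O(Be^s)$. It vanishes for large $B$ if $\xi\notin\Eff(X)^\vee$. For interior $\xi$ we apply \eqref{eq:box}; this is legitimate because $\{\mathsf H=1\}$ is null, by homogeneity.

Dominated convergence and integration over $s$ give the asymptotic formula, with
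\begin{equation}\label{eq:constant}
\mathsf c=\frac1{(b-1)!}\int_{\Eff(X)^\vee}e^{-\langle L,a\rangle}\,\mathrm da\ \sum_\cT\int_{[T]^1}\int_{\cT(\A)}\frac{\delta_\epsilon(u)\,\psi(t^{-1}u)}{\mathsf H(u)}\,\mathrm d\mu_\cT(u)\,\mathrm dt.
\end{equation}

A Campana point lifts to a rational point of some $Y_\sigma$. Its translates by $e^{\mathfrak a}$ lie in the open set on which $\delta_\epsilon$ and all the $e_\beta$ equal one. For some such translate $u$ and some $t$, we have $\psi(t^{-1}u)>0$. Hence $\mathsf c>0$. \qed

\section{The leading constant}\label{sec:constant}

We now assume that the $m_\alpha$ are prime to $\#\Pic\bar H$.

\begin{lem}
We have $\Br\bar Y_\sigma=0$.
\end{lem}

\begin{proof}
Since $H$ is connected, $\Br\bar X=0$ \cite[Th\'eor\`eme 5.1]{BDH}. Hence $\Br\bar\cT=0$ \cite{HS}. By Lemma~\ref{lem:brauer}, a class on $\bar Y_\sigma$ is the pullback of some $\beta\in\Pic\bar H\subset\Br\bar V$. Corestriction shows that $\deg(Y_\sigma/\cT)\,\beta$ extends to $\bar\cT$, and so vanishes. This degree is prime to the order of $\beta$.
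\end{proof}

In what follows, integrals with a factor $\delta_\epsilon$ are understood as Euler products.

\begin{lem}\label{lem:poisson}
Let $\varphi\in C_c(\cT(\A))$ be a product function, locally constant at the finite places. Then
\[
\mu_\cT(\delta_\epsilon\varphi)=\prod_\alpha\frac1{m_\alpha}\ \sum_\chi\int\delta_\epsilon\,\varphi\cdot(\chi\circ\pi)\prod_\alpha|s_\alpha|^{-\epsilon_\alpha}\,\mathrm d\tau_\cT .
\]
Here $\chi=(\chi_\alpha)$ runs over tuples of Hecke characters of the fields $F_\alpha$ with $\chi_\alpha^{m_\alpha}=1$.
\end{lem}

\begin{proof}
The local fibre integrals are invariant under units at almost all places. So only finitely many $\chi$ contribute.

Let $S'$ be a large finite set of places. Restrict both sides to points for which all valuations of $s_\alpha$ outside $S'$ are divisible by $m_\alpha$. Both sides are recovered as $S'$ grows, by monotone convergence on the left and by the estimates in Lemma~\ref{lem:tail} on the right.

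After integrating over the fibres of $\pi$, the restricted identity becomes an identity of measures in each variable $n_\alpha$. We write $F,m,S$ for $F_\alpha$, $m_\alpha$ and the set of places above $S'$. At a place outside $S$, the pushforward of $\mathrm dz$ under $z\mapsto\sigma z^m$ and the measure $|n|^{1/m-1}\mathrm dn$ agree on the relevant unit-invariant functions.

At $S$, the class $\sigma$ runs over $\mathcal O_S^\times/m$. The pushforward of $\mathrm dz$ is $\#\mu_m(F_S)\,|n|^{1/m-1}\mathrm dn$ on $\sigma F_S^{\times m}$. Let $j$ be the order of the kernel of $\mathcal O_S^\times/m\to F_S^\times/m$. The left side thus has density $j\,\#\mu_m(F_S)/\#\mu_m(F)$ on the group $\mathcal O_S^\times F_S^{\times m}$.

By orthogonality, the right side has density $m^{-1}[F_S^\times:\mathcal O_S^\times F_S^{\times m}]$ on the same group. The two densities agree, because
\[
\#(F_S^\times/m)=m^{\#S}\,\#\mu_m(F_S),\qquad\#(\mathcal O_S^\times/m)=m^{\#S-1}\,\#\mu_m(F).\qedhere
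\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:constant}]
Lemma~\ref{lem:poisson} extends to continuous factors at finitely many places by approximation. Substitute it into \eqref{eq:constant}. The integral over $[T]^1$ kills $\chi$ unless it is trivial on the image of $T(\A)\to R(\A)$.

For the remaining $\chi$, we use the decomposition of Tamagawa measure along a torsor \cite[Sections 4--5]{Sal}. The measure $\mathsf H^{-1}\prod|s_\alpha|^{-\epsilon_\alpha}\tau_\cT$ is the product of Tamagawa measure on the fibres and the measure on $X$ that defines $\widehat\tau$. So the term for $(\cT,\chi)$ is $\tau(T)$ times the integral of $\delta_\epsilon\cdot\chi\circ\pi$ over the image of $\cT(\A)$ in $X(\A)$.

These images cover $X(\A)^{\Br_1X}$. The torsors lifting a given adelic point form an orbit of $\mathrm{Sha}^1(T)$ \cite{CTS}. The group
\[
C(T)=\big(T(\A_{\bar F})/T(\bar F)\big)^{\operatorname{Gal}(\bar F/F)}
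\]
is an extension of $\mathrm{Sha}^1(T)$ by $T(\A)/T(F)$. It acts simply transitively on the pairs $(\cT,u\bmod T(F))$ above the given point, and it multiplies $\chi(\pi(u))$ by the character induced by $\chi$.

By Tate--Nakayama duality, this character is trivial exactly when $\chi\in H^2(F,\widehat R)$ maps to zero in $H^2(F,\widehat T)$. So only these $\chi$ survive the sum over $\cT$. By Ono's formula they come with the factor
\[
\tau(T)\,\#\mathrm{Sha}^1(T)=\#H^1(F,\widehat T)=\#(\Br_1X/\Br F).
\]

Finally, consider the residue sequence
\[
0\to\Br_1X/\Br F\to\Br_1U/\Br F\to H^2(F,\widehat R)\to H^2(F,\widehat T).
\]
It identifies the surviving $\chi$ with $\Br_1(X,D_\epsilon)/\Br_1X$. Suppose that $\beta$ has residues $\chi$. Its pullback to $V$ differs from $\sum_\alpha\operatorname{cor}_{F_\alpha/F}(\chi_\alpha,s_\alpha)$ by an element of $\Br_1\cT$, which is constant. Thus $e_\beta=\chi\circ\pi$, up to a sign convention that does not affect the sum.

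Orthogonality for the finite group $\Br_1X/\Br F$ now turns the sum over $\cT$ in \eqref{eq:constant} into $\prod_\alpha m_\alpha^{-1}\sum_\beta\widehat\tau(\beta)$.
\end{proof}

\end{document}
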